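\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\avind}{\overline{\mathrm{ind}}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Contractible closed geodesics and the fundamental group]{Contractible closed geodesics\\ and the fundamental group}
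\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed Finsler manifold of dimension at least two with virtually infinite cyclic fundamental group has infinitely many contractible closed geodesics. The same holds on the product of a torus with a simply connected closed manifold, both of positive dimension. Neither non-degeneracy nor reversibility is assumed. The essential case is $S^1\times S^n$, where the result appears to be new even for Riemannian metrics. The proof plays an equivariant form of Bangert's homotopy against Smith theory with twisted coefficients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}
Whether a closed manifold must carry infinitely many closed geodesics depends both on its topology and on the class of metrics. (We always count closed geodesics by their images.) For a simply connected manifold whose rational cohomology ring is not generated by one element, the answer is positive for every Finsler metric \cite{GM69,VS76,Mat80}. For spheres and projective spaces it is positive for Riemannian metrics, by the theorem of Bangert and Franks on $S^2$ \cite{Ban93,Fra92} and by the recent preprints \cite{Ope26,CDZ26}. It is negative for Finsler metrics, because of Katok's examples \cite{Zil83}.

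When the fundamental group is infinite cyclic, Bangert and Hingston \cite{BH84} found infinitely many closed geodesics in the homotopy classes of the prime multiples of a generator. Their theorem has been extended to isometry-invariant geodesics \cite{Maz15,MM17} and to other fundamental groups, in part for generic metrics \cite{SZ23,CM24}. The closed geodesics that it provides are not contractible, and this is what allows one to tell them apart: iteration changes a homotopy class of infinite order.

The contractible class is preserved by iteration, and there the difficulties of the simply connected case come back. A closed manifold that is not aspherical has one contractible closed geodesic, by the argument of Lyusternik and Fet. There are infinitely many if the space of contractible loops has unbounded Betti numbers \cite{GM69}, and a complicated word problem also forces many of them \cite{Nab96}. Neither criterion applies to $S^1\times S^n$, and Katok's metrics on the second factor leave room for doubt. As far as we know, the question whether every metric on $S^1\times S^n$ has infinitely many contractible closed geodesics was open for all $n\geq2$, even in the Riemannian case. We answer it for the whole class of manifolds to which this example belongs.

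\begin{thm}\label{t:main}
Let $(M,F)$ be a closed connected Finsler manifold of dimension at least two, whose fundamental group has an infinite cyclic subgroup of finite index. Then $(M,F)$ has infinitely many contractible closed geodesics.
\end{thm}

Equivalently, the universal cover has infinitely many closed geodesics up to deck transformations. The core of the proof is the next statement, which also allows larger fundamental groups.

\begin{thm}\label{t:product}
Let $(M,F)$ be a closed connected Finsler manifold. Assume that a finite cover of $M$ is homotopy equivalent to $S^1\times Y\times N$, where $Y$ is a connected CW complex and $N$ is a simply connected finite complex with non-zero reduced rational homology. Then $(M,F)$ has infinitely many contractible closed geodesics.
\end{thm}

Neither the factor $S^1$ nor the factor $N$ can be dropped, as Katok's spheres and flat tori show. Theorem~\ref{t:product} applies, for instance, to every Finsler metric on $T^b\times S^n$ or $T^b\times\C P^n$ with $b\geq1$ and simply connected second factor, and on any compact connected Lie group with infinite fundamental group that is not a torus.

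\subsection{Bangert's homotopy and Smith theory}
Bangert \cite{Ban80} observed that a homotopy can be applied to a long loop one piece at a time, at a cost that does not grow with the loop. Mazzucchelli \cite{Maz15} used this to show that high iterates of an isometry-invariant geodesic are not mountain passes, and deduced a multiplicity theorem for isometries homotopic to the identity. We apply the same device to a particular isometry homotopic to the identity: the deck transformation $z$ that unwinds the factor $S^1$. It shows that $z-1$ annihilates the homology of a sublevel set of the length as soon as the level is raised by a constant.

Suppose that there are only finitely many contractible closed geodesics. Then the homology of the sublevel sets, with coefficients in the field $\F_p(z)$, has bounded dimension. Smith theory compares the levels $t$ and $t/p$, and forces the equivariant homology to have a very rigid form on most intervals of levels. An equivariant version of Bangert's homotopy then shows that almost no ordinary homology can be created on such intervals. This contradicts a theorem of Sullivan.

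The idea of opposing a uniform bound on a filtered homology to a Smith inequality is taken from Shelukhin's work on the Hofer--Zehnder conjecture \cite{She22}, which builds on \cite{Sei15,SZ21}. It was brought to dynamically convex Reeb flows by \c{C}ineli, Ginzburg and G\"urel \cite{CGG24}. The families of level sets of polynomials in Lemma~\ref{l:Bangert} are modelled on the sweepouts of Gromov and Guth \cite{Gut09}. We use no Floer theory, and no result from \cite{Ope26,CDZ26}.

Our theorems support the following statement, which we do not prove in general; see Remark~\ref{r:higher_rank}.

\begin{conj}
A closed Finsler manifold that has infinite fundamental group and is not aspherical has infinitely many contractible closed geodesics.
\end{conj}

\subsection{Organization of the paper}
Sections~\ref{s:energy}, \ref{s:topology} and~\ref{s:local} set up the Morse theory of contractible loops with twisted coefficients, and Section~\ref{s:Bangert} contains the equivariant form of Bangert's homotopy (Lemma~\ref{l:Bangert}). We prove Theorem~\ref{t:product} in Section~\ref{s:products}, and we deduce Theorem~\ref{t:main} in Section~\ref{s:cyclic}.

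\section{Preliminaries}

\subsection{The energy function}\label{s:energy}

Let $(M,F)$ be a closed connected Finsler manifold of dimension $n$, and let $\Lambda$ be the Hilbert manifold of \emph{contractible} $W^{1,2}$ loops $\gamma:S^1=\R/\Z\to M$. The circle acts on $\Lambda$ by $(\theta\cdot\gamma)(x)=\gamma(x+\theta)$, and we write $\gamma^m(x)=\gamma(mx)$. The energy and the length
\[
E(\gamma)=\int_0^1F(\dot\gamma)^2\,\diff x,\qquad L(\gamma)=\int_0^1F(\dot\gamma)\,\diff x
\]
are invariant, and $L\leq\sqrt E$. The energy has locally Lipschitz differential and satisfies the Palais--Smale condition \cite{Mer77}. Its critical points are the constant loops and the contractible closed geodesics. For $t>0$ we set
\[
\Lambda^t:=\{\gamma\in\Lambda\ |\ E(\gamma)<t^2\}.
\]

For $k$ large, $\Lambda^t$ deformation retracts onto its subspace of geodesic polygons with $k$ sides, each travelled in time $1/k$. This subspace is identified with an open subset of $M^k$. The deformation commutes with the subgroup $\Z/k\subset S^1$, and it increases neither $E$ nor $L$.

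\begin{lem}\label{l:length}
The inclusion $\Lambda^t\subset\{L<t\}$ is a weak homotopy equivalence.
\end{lem}

\begin{proof}
Take a compact family of loops of length less than $t$, and deform it as above to a family of polygons. A polygon whose sides have lengths $\ell_i$ and are travelled in times $\tau_i$ has energy $\sum\ell_i^2/\tau_i$, a convex function of the $\tau_i$. We move each $\tau_i$ linearly from $1/k$ to $(\ell_i+\delta)/(L+k\delta)$. The final energy is at most $L(L+k\delta)$, which is less than $t^2$ on the whole family if $\delta>0$ is small. By convexity, the loops that started in $\Lambda^t$ never leave it.
\end{proof}

\subsection{Topology of the space of contractible loops}\label{s:topology}

Let $\hat M\to M$ be a connected infinite cyclic cover, and let $z$ generate its deck group. The contractible loops of $\hat M$ form an infinite cyclic cover $\hat\Lambda\to\Lambda$, on which the circle action commutes with $z$. For an invariant subset $Z\subset\Lambda$ and $1\leq j\leq\infty$ we set
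\[
Z_j:=(Z\times S^{2j-1})/S^1,
\]
where $\theta$ acts on the unit sphere of $\C^j$ as multiplication by $e^{2\pi i\theta}$. Thus $Z_1\cong Z$, and $Z_\infty$ is the Borel construction. Each $Z_j$ inherits an infinite cyclic cover, so that its homology with coefficients in any $\Z[z^{\pm1}]$-module $A$ is defined. We write $H^{S^1}_*(Z;A):=H_*(Z_\infty;A)$, and we use the same notation for pairs. An equivariant inclusion that is a weak homotopy equivalence induces isomorphisms on all these groups.

Given a prime $p$, we shall use the discrete valuation ring
\[
\OO:=\F_p[z]_{(z-1)},
\]
its field of fractions $\KK=\F_p(z)$, and its residue field $\F_p=\OO/(z-1)$. On $\Z$, $\Q$, $\F_p$ and on any field denoted by $\K$, we let $z$ act trivially, so that these coefficients give ordinary homology. For a module $H$ over a principal ideal domain, $\gen H$ denotes the least number of generators. It does not increase on passing to submodules or quotients, and it is subadditive in exact sequences.

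We denote by $u$ the cap product with the Euler class of the circle action. For every invariant pair $W$ and finite $j$ there is a Gysin sequence
\begin{equation}\label{e:Gysin}
\cdots\to H_d(W_j;A)\to H^{S^1}_d(W;A)\xrightarrow{\ u^j\ }H^{S^1}_{d-2j}(W;A)\to H_{d-1}(W_j;A)\to\cdots
\end{equation}
We put
\[
v(t):=\dim_{\KK}H_*(\Lambda^t;\KK).
\]
The next lemma is the classical Smith inequality, with its error term made explicit.

\begin{lem}\label{l:Smith}
Assume that $\pi_1(M)$ has no element of order $p$, and that $v(t)$ and $v(t/p)$ are finite. Then
\[
v(t)=v(t/p)+2\dim_{\KK}\coker\big(u:H^{S^1}_*(\Lambda^t;\KK)\to H^{S^1}_{*-2}(\Lambda^t;\KK)\big).
\]
\end{lem}

\begin{proof}
Let $\HH_d=H^{S^1}_d(\Lambda^t;\KK)$. By~\eqref{e:Gysin} with $j=1$, these spaces are finite dimensional and
\[
v(t)=\dim\ker u+\dim\coker u.
\]
In particular $u$ is bijective in high degrees. Summing $\dim\HH_i-\dim\HH_{i-2}$ over $i\leq d$, we obtain for $d$ large
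\[
\dim\HH_d+\dim\HH_{d-1}=\dim\ker u-\dim\coker u.
\]
It remains to identify the left-hand side with $v(t/p)$.

Let $\Gamma=\Z/p\subset S^1$. The space $(\Lambda^t\times S^\infty)/\Gamma$ is a circle bundle over $\Lambda^t_\infty$, whose Euler class acts as $pu=0$. Hence
\[
\dim H^\Gamma_d(\Lambda^t;\KK)=\dim\HH_d+\dim\HH_{d-1}.
\]
Now replace $\Lambda^t$ by a space of polygons with $k$ sides, where $k$ is a large multiple of $p$. This is a smooth $\Gamma$-manifold of dimension $kn$, and the action is free outside the fixed set. Therefore the $\Gamma$-equivariant homology of $\Lambda^t$ relative to the fixed set is the homology of the quotient pair, and it vanishes above degree $kn$.

Since $\pi_1(M)$ has no element of order $p$, the map $\gamma\mapsto\gamma^p$ identifies $\Lambda^{t/p}$ with the fixed set in $\Lambda^t$. It also identifies their cyclic covers. For $d$ large we conclude that
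\[
\dim H^\Gamma_d(\Lambda^t;\KK)=\dim H_d(\Lambda^{t/p}\times B\Gamma;\KK)=v(t/p).\qedhere
\]
\end{proof}

Our source of homology is the following result from \cite{Sul75}; see also \cite{VS76}.

\begin{lem}[Sullivan]\label{l:Sullivan}
Let $N$ be a simply connected finite complex with non-zero reduced rational homology. The rational homology of the free loop space of $N$ is non-zero in all the degrees of an infinite arithmetic progression.\hfill\qed
\end{lem}

\subsection{Local properties of closed geodesics}\label{s:local}

In this subsection we assume that
\begin{equation}\label{e:finite}
(M,F)\text{ has only finitely many contractible closed geodesics.}
\end{equation}
Then there are closed geodesics $\gamma_1,\dots,\gamma_r\in\Lambda$, of lengths $T_1,\dots,T_r$, such that the non-constant critical points of $E$ form the circles $S^1\cdot\gamma_i^m$ with $m\geq1$. We set
\[
\Sp:=\{mT_i\ |\ 1\leq i\leq r,\ m\geq1\},
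\]
and we call $t>0$ \textbf{regular} if $t\notin\Sp$. If $t$ is smaller than all the $T_i$, then $\Lambda^t$ is homotopy equivalent to $M$.

A prime $p$ is \textbf{admissible} if it does not divide the order of the isotropy group of any $\gamma_i$. In this case $\pi_1(M)$ has no element of order $p$. Indeed, such an element would be represented by an iterate of a prime closed geodesic $c$ of finite order in $\pi_1(M)$. Some $\gamma_i$ is, up to a shift, an iterate $c^k$. The order of $c$ divides $k$, and thus $p$ would divide $k$.

Let $\gamma$ be a critical point of length $c>0$, and let $U$ be a small invariant tubular neighborhood of $S^1\cdot\gamma$. The local homology $C_*(\gamma;A)$ is the homology of the invariant pair
\[
\big((U\cap\Lambda^c)\cup S^1\cdot\gamma,\ U\cap\Lambda^c\big).
\]
If $a<b$ are regular and $[a,b]\cap\Sp=\{c\}$, then $H_*(\Lambda^b,\Lambda^a;A)$ is the direct sum of the local homologies of the critical circles of length $c$. The same holds for equivariant homology. If $[a,b]\cap\Sp$ is empty, the inclusion $\Lambda^a\subset\Lambda^b$ is a homotopy equivalence.

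The space $U_\infty$ is a classifying space for the finite isotropy group of $\gamma$. Hence its infinite cyclic cover is trivial, and so is that of $U$. In other words, \emph{the twisting of the coefficients is invisible in local homology}.

The next lemma comes from \cite{Bot56,GM69}. For Finsler metrics see \cite{Mat80,Rad92,Lu15}.

\begin{lem}[Bott, Gromoll--Meyer]\label{l:GM}
For each $i$ the following hold.
\begin{itemize}
\item[(i)] The numbers $\gen C_*(\gamma_i^m;\Z)$ are bounded independently of $m$.
\item[(ii)] For any coefficients, $C_d(\gamma_i^m)=0$ unless $\ind(\gamma_i^m)\leq d\leq\ind(\gamma_i^m)+2n$.
\item[(iii)] There is $\avind(\gamma_i)\geq0$ such that $|\ind(\gamma_i^m)-m\,\avind(\gamma_i)|\leq n$ for all $m$. If $\avind(\gamma_i)=0$, all the indices $\ind(\gamma_i^m)$ vanish.\hfill\qed
\end{itemize}
\end{lem}

Part~(i) is usually stated over a field, but the proof gives the integral version. It shows that the local homology of a slice transverse to $S^1\cdot\gamma_i^m$ is, up to a shift of degree, that of one of finitely many isolated critical points of smooth functions in finite dimension. These groups are finitely generated, and one concludes with the Wang sequence.

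\begin{lem}\label{l:bounds}
There is a constant $\kappa>0$, independent of $p$ and of the coefficients, with the following properties.
\begin{itemize}
\item[(a)] For regular $a<b$, finite $j$, and $A\in\{\Z,\Q,\F_p,\OO,\KK\}$,
\[
\gen H_*(\Lambda^b_j,\Lambda^a_j;A)\leq j\kappa(b-a+1).
\]
\item[(b)] For every field $\K$ and $d>2n$ we have $\dim H_d(\Lambda;\K)\leq\kappa$. If $t>\kappa d$, the maps $H_d(\Lambda^t;\K)\to H_d(\Lambda;\K)$ and $H_d(\hat\Lambda^t;\K)\to H_d(\hat\Lambda;\K)$ are onto.
\item[(c)] Let $p$ be admissible, and let $a<b$ be regular with $[a,b]\cap\Sp=\{c\}$ and $c\notin p\Sp$. Then $H^{S^1}_*(\Lambda^b,\Lambda^a;\OO)$ is a free $\OO$-module on which $u=0$. Its rank is at most $\sum\dim C_*(\gamma;\F_p)$, the sum being over the critical circles of length $c$. The total of these sums over all $c\in\Sp\cap[a',b']$ is at most $\kappa(b'-a'+1)$, for any $0<a'<b'$.
\end{itemize}
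\end{lem}

\begin{proof}
An interval $[a,b]$ contains the lengths of at most $\sum_i\big((b-a)/T_i+1\big)$ critical circles. Together with Lemma~\ref{l:GM}(i) and universal coefficients, this gives (a) for $j=1$ and the last assertion of (c). For general $j$, use the Serre spectral sequence of the fibration over $\C P^{j-1}$.

If $C_d(\gamma_i^m)\neq0$ with $d>2n$, then $\avind(\gamma_i)>0$ and $|m\,\avind(\gamma_i)-d|\leq3n$. Thus boundedly many critical circles contribute in degree $d$, and their lengths are at most a constant times $d$. This proves (b).

In case (c), every critical circle of length $c$ has an isotropy group of order prime to $p$. Hence $H^2(U_\infty;\F_p)=0$, and $u$ vanishes on the equivariant local homology with coefficients in $\F_p$. By~\eqref{e:Gysin}, the latter is a quotient of $C_*(\gamma;\F_p)$. The groups with coefficients in $\OO$ are obtained by tensoring with $\OO$ over $\F_p$.
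\end{proof}

\subsection{Bangert's homotopy and the circle action}\label{s:Bangert}

Assume now that $M$ is homotopy equivalent to the product of $S^1$ with a connected space, and let $\hat M$ be the cover that unwinds this circle. The rotations of the circle give a loop in the space of self-maps of $M$, in the component of the identity. After moving its base point and smoothing, we obtain a smooth homotopy
\[
I_s:M\to M,\qquad s\in[0,1],\qquad I_0=I_1=\id.
\]
It lifts to a homotopy of $\hat M$ from the identity to $z$, through maps that commute with $z$.

Applying $I_s$ to a whole loop may multiply its length by a constant factor. Following Bangert, we apply it only on short arcs that sweep across the loop, which merely adds a constant. We need to do this in a way that is compatible with the circle action.

\begin{lem}\label{l:Bangert}
For each finite $j$ there is $B_j>0$ such that, for all $0<a<b$, $B\geq B_j$, and all coefficients $A$, the images of the homomorphisms
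\begin{align*}
H_*(\Lambda^b_j;A)&\to H_*(\Lambda^{b+B}_j;A),\\
H_*(\Lambda^b_j,\Lambda^a_j;A)&\to H_*(\Lambda^{b+B}_j,\Lambda^{a+B}_j;A)
\end{align*}
are annihilated by $z-1$.
\end{lem}

\begin{proof}
To $w=(w_1,\dots,w_j)\in S^{2j-1}$ we associate the trigonometric polynomial
\[
P_w(x):=\mathrm{Re}\sum_{k=1}^j w_k^k\,e^{2\pi ikx}.
\]
It is non-constant, it has at most $2j$ critical points, and $|P_w|\leq j$. Moreover
\begin{equation}\label{e:equivariance}
P_{\theta\cdot w}(x)=P_w(x+\theta).
\end{equation}
All level sets of $P_w$ are finite. By compactness there is $\epsilon\in(0,1)$ such that, for all $w$ and all $s\in[-j,j+1]$, the set $\{|P_w-s|\leq\epsilon\}\subset S^1$ has measure at most $b^{-2}$.

Let $\chi:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $s\in[-j,j+1]$ we define
\[
\tau_{s,w}(x):=\chi\Big(\frac{s-P_w(x)}{\epsilon}\Big),\qquad
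\Phi_s(\gamma,w)(x):=I_{\tau_{s,w}(x)}(\gamma(x)).
\]
The function $\tau_{s,w}$ has total variation at most $2j$, since the circle splits into at most $2j$ arcs on which it is monotone. It takes the values $0$ or $1$ outside a set $J$ of measure at most $b^{-2}$.

Choose $K$ such that $F(\diff I_s\,\xi)\leq KF(\xi)$ for all $s$ and $\xi\in TM$, and $F(\pm\partial_sI_s)\leq K$. For $\gamma\in\Lambda^b$, the triangle and Cauchy--Schwarz inequalities give
\[
L(\Phi_s(\gamma,w))\leq L(\gamma)+K\int_JF(\dot\gamma)\,\diff x+2jK\leq L(\gamma)+(2j+1)K.
\]
We set $B_j:=(2j+1)K$.

By~\eqref{e:equivariance}, the formula $[\gamma,w]\mapsto[\Phi_s(\gamma,w),w]$ defines a homotopy of maps $\Lambda^b_j\to\{L<b+B\}_j$. It sends $\Lambda^a_j$ into $\{L<a+B\}_j$. We have $\tau_{-j,w}\equiv0$ and $\tau_{j+1,w}\equiv1$. Therefore the homotopy lifts to the cyclic covers as a homotopy from the inclusion to the inclusion followed by $z$, through maps commuting with $z$. The associated chain homotopy is $\Z[z^{\pm1}]$-linear, and so the inclusion followed by $z-1$ is zero in homology with any coefficients. By Lemma~\ref{l:length}, the sublevel sets of the length can be replaced by those of the energy.
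\end{proof}

\section{Multiplicity results}

A closed Finsler manifold satisfies~\eqref{e:finite} if and only if a finite cover does. We shall therefore pass to finite covers freely.

\subsection{Products with a circle}\label{s:products}

Throughout this subsection $M$ is homotopy equivalent to $S^1\times Y\times N$, as in Theorem~\ref{t:product}, and we assume by contradiction that~\eqref{e:finite} holds. The free loop space of $N$ is a homotopy retract of $\Lambda$. By Lemmas~\ref{l:Sullivan} and~\ref{l:bounds}(b), there is $\beta>0$ such that
\begin{equation}\label{e:linear}
\dim H_*(\Lambda^t;\Q)\geq\beta t\qquad\text{for all large }t.
\end{equation}
In particular $\Sp$ is not empty.

Fix an admissible prime $p$. A \textbf{gap} is a connected component of $(0,\infty)\setminus\Sp$. Its length is at most $T_1$, and the groups $H^{S^1}_*(\Lambda^t;\KK)$ do not change while $t$ varies in it. We call the gap \textbf{bad} if $u$ is not surjective on these groups.

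\begin{lem}\label{l:few_bad}
The number of bad gaps that meet $(0,T]$ is $o(T)$ as $T\to\infty$.
\end{lem}

\begin{proof}
Let $t$ be regular, and choose $B\in[B_1,B_1+1]$ such that $t+B$ is regular. Since $z-1$ is invertible in $\KK$, Lemma~\ref{l:Bangert} says that $H_*(\Lambda^t;\KK)\to H_*(\Lambda^{t+B};\KK)$ is zero. Hence $H_*(\Lambda^t;\KK)$ is a quotient of $H_{*+1}(\Lambda^{t+B},\Lambda^t;\KK)$, and Lemma~\ref{l:bounds}(a) gives
\[
v(t)\leq v_0:=\kappa(B_1+2).
\]
If $t$ is regular, so is $t/p$. Let $\mathcal B$ be the union of the bad gaps. By Lemma~\ref{l:Smith}, for all $T\geq p$,
\[
2\int_{\mathcal B\cap[1,T]}\frac{\diff t}{t}\leq\int_1^T\big(v(t)-v(t/p)\big)\frac{\diff t}{t}\leq\int_{T/p}^Tv(t)\frac{\diff t}{t}\leq v_0\log p.
\]
The integral of $1/t$ over $\mathcal B\cap[1,\infty)$ is thus finite, and this implies that $\mathcal B\cap(0,T]$ has measure $o(T)$. For each $\epsilon>0$, only $o(T)$ bad gaps of length at least $\epsilon$ meet $(0,T]$.

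If $\epsilon$ is small, a gap of length less than $\epsilon$ has the form $(mT_i,m'T_k)$ with $T_i/T_k$ irrational. For such $i$ and $k$, the sequence $mT_i$ is equidistributed modulo $T_k$. Hence the integers $m$ that can occur have upper density at most $\epsilon/T_k$. The number of gaps shorter than $\epsilon$ that meet $(0,T]$ is therefore at most
\[
\epsilon\Big(\sum_iT_i^{-1}\Big)^2T+o(T).
\]
Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

We call an interval $[a,b]$ with regular endpoints \textbf{good} if it meets neither $p\Sp$ nor a bad gap. On such an interval the critical circles cannot cancel one another in equivariant homology.

\begin{lem}\label{l:free}
If $[a,b]$ is good, then $H^{S^1}_*(\Lambda^b,\Lambda^a;\OO)$ is a free $\OO$-module of rank at most $\kappa(b-a+1)$.
\end{lem}

\begin{proof}
We may assume that $[a,b]$ meets $\Sp$. Choose regular values $a=t_0<\dots<t_k=b$ with exactly one element of $\Sp$ between any two consecutive ones. We abbreviate $\HH(t)=H^{S^1}_*(\Lambda^t;\OO)$ and $\HH(t,t')=H^{S^1}_*(\Lambda^t,\Lambda^{t'};\OO)$. Tensoring these modules with $\KK$ gives the homology with coefficients in $\KK$.

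The map $\HH(t_i)\otimes\KK\to\HH(t_i,t_{i-1})\otimes\KK$ commutes with $u$. The operator $u$ is onto on the source, because $t_i$ is not in a bad gap, and it is zero on the target, by Lemma~\ref{l:bounds}(c). So this map vanishes, and $\HH(t_{i-1})\otimes\KK\to\HH(t_i)\otimes\KK$ is onto. Consequently $\HH(a)\otimes\KK\to\HH(t_i)\otimes\KK$ is onto, and
\begin{equation}\label{e:vanishing}
\HH(t_i)\otimes\KK\to\HH(t_i,a)\otimes\KK\quad\text{is zero for all }i.
\end{equation}

Assume inductively that $\HH(t_i,a)$ is free. The connecting homomorphism $\HH(t_{i+1},t_i)\to\HH(t_i,a)$ factors through $\HH(t_i)$. By~\eqref{e:vanishing} its image is torsion, and hence zero. We obtain an exact sequence
\[
0\to\HH(t_i,a)\to\HH(t_{i+1},a)\to\HH(t_{i+1},t_i)\to0.
\]
Freeness and the bound on the rank now follow from Lemma~\ref{l:bounds}(c).
\end{proof}

The next lemma is where the equivariant form of Bangert's homotopy is needed. We set $e_j:=2j\kappa(B_j+2)$, a number that depends neither on $p$ nor on the interval.

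\begin{lem}\label{l:little_homology}
If $[a,b]$ is good, then for every $j\geq1$
\[
\dim H_*(\Lambda^b,\Lambda^a;\F_p)\leq\frac{2\kappa(b-a+1)}{j}+2e_j.
\]
\end{lem}

\begin{proof}
Let $W=(\Lambda^b,\Lambda^a)$, and let $\HH=H^{S^1}_*(W;\OO)$. By Lemma~\ref{l:free} this is a free module of rank $\rho\leq\kappa(b-a+1)$. We disregard the grading and view $u$ as a square matrix of size $\rho$ over $\OO$. Let $\alpha$ be the number of diagonal entries of its Smith normal form that are divisible by $z-1$, zeros included.

Since $\HH$ is free, $H^{S^1}_*(W;\F_p)=\HH/(z-1)\HH$. The kernel and the cokernel of $u$ on this space have dimension $\alpha$. By~\eqref{e:Gysin} with $j=1$,
\[
\dim H_*(W;\F_p)=2\alpha.
\]
We must show that $\alpha\leq\rho/j+e_j$, and we may assume that $\alpha>e_j$.

Choose $B\in[B_j,B_j+1]$ such that $a+B$ and $b+B$ are regular. By Lemma~\ref{l:Bangert}, the submodule $(z-1)H_*(W_j;\OO)$ lies in the kernel of the composition
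\[
H_*(\Lambda^b_j,\Lambda^a_j;\OO)\to H_*(\Lambda^{b+B}_j,\Lambda^a_j;\OO)\to H_*(\Lambda^{b+B}_j,\Lambda^{a+B}_j;\OO).
\]
The kernel of the first map is a quotient of $H_{*+1}(\Lambda^{b+B}_j,\Lambda^b_j;\OO)$. That of the second is a quotient of $H_*(\Lambda^{a+B}_j,\Lambda^a_j;\OO)$. By Lemma~\ref{l:bounds}(a), the kernel of the composition is generated by $e_j$ elements or fewer. Now~\eqref{e:Gysin} embeds $\coker(u^j:\HH\to\HH)$ into $H_*(W_j;\OO)$, and so
\[
\gen\big((z-1)\coker u^j\big)\leq e_j.
\]
This means that at most $e_j$ diagonal entries of the Smith normal form of $u^j$ are divisible by $(z-1)^2$, zeros included.

Let $k=\rho-\lfloor e_j\rfloor$. At least $k$ diagonal entries of that normal form have valuation at most one. Hence the exterior power $\bigwedge^k(u^j)$ is not divisible by $(z-1)^{k+1}$.

On the other hand, any $k$ diagonal entries of the normal form of $u$ include at least $k-(\rho-\alpha)=\alpha-\lfloor e_j\rfloor$ non-units. Hence $\bigwedge^ku$ is divisible by $(z-1)^{\alpha-\lfloor e_j\rfloor}$, and $\bigwedge^k(u^j)=(\bigwedge^ku)^j$ is divisible by the $j$-th power of this element. We conclude that $j(\alpha-e_j)\leq k\leq\rho$.
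\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:product}]
We fix, in this order, an integer $j$, a number $\ell\geq\max\{1,T_1\}$, and an admissible prime $p$, such that
\begin{equation}\label{e:choices}
\frac{4\kappa}{j}\leq\frac\beta4,\qquad 2e_j\leq\frac{\beta\ell}{4},\qquad\frac{2\kappa\ell}{p}\sum_iT_i^{-1}\leq\frac\beta4.
\end{equation}
Choose $a_0\in(0,\min_iT_i)$ such that all the numbers $a_k:=a_0+k\ell$ are regular, and set
\[
h_k:=\dim H_*(\Lambda^{a_{k+1}},\Lambda^{a_k};\Q).
\]
By Lemma~\ref{l:bounds}(a) we always have $h_k\leq2\kappa\ell$. The same lemma shows that the integral homology of this pair is finitely generated, so that $h_k$ is at most the corresponding dimension over $\F_p$. Lemma~\ref{l:little_homology} and~\eqref{e:choices} then give $h_k\leq\beta\ell/2$ whenever $[a_k,a_{k+1}]$ is good.

Among the first $K$ intervals $[a_k,a_{k+1}]$, at most $a_K\sum_i(pT_i)^{-1}$ meet $p\Sp$. A gap meets at most two of these intervals. By Lemma~\ref{l:few_bad}, only $o(K)$ of them meet a bad gap. Therefore
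\begin{align*}
\dim H_*(\Lambda^{a_K};\Q)
&\leq\dim H_*(M;\Q)+\sum_{k<K}h_k\\
&\leq\frac{\beta\ell K}{2}+\frac{2\kappa\ell\,a_K}{p}\sum_iT_i^{-1}+o(K)
\leq\frac{3\beta}{4}\,a_K+o(K).
\end{align*}
For $K$ large this contradicts~\eqref{e:linear}.
\end{proof}

\subsection{Virtually cyclic fundamental groups}\label{s:cyclic}

We now turn to Theorem~\ref{t:main}. Passing to a finite cover, we assume that $M$ is orientable and $\pi_1(M)\cong\Z$. We write $X=\hat M$ for the universal cover, so that $\hat\Lambda$ is the free loop space of $X$. We assume by contradiction that~\eqref{e:finite} holds, and we shall show that $M$ satisfies the hypothesis of Theorem~\ref{t:product}.

\begin{lem}\label{l:finite_dimensional}
For every field $\K$, the vector space $H_*(X;\K)$ is finite dimensional.
\end{lem}

\begin{proof}
We omit $\K$ from the notation. Suppose that $k\geq2$ is the least degree in which $H_k(X)$ is infinite dimensional. Let $\Omega X$ be the space of loops based at a point $x$. The Serre spectral sequence of the path fibration shows that $H_i(\Omega X)$ is finite dimensional for $i\leq k-2$. It then shows that the image of the homology suspension $\sigma:H_{k-1}(\Omega X)\to H_k(X)$ has finite codimension.

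Lift a triangulation of $M$ to $X$. The simplicial chains form a complex of finitely generated free modules over the principal ideal domain $R=\K[z^{\pm1}]$. As $H_k(X)$ is infinite dimensional, there is a non-zero $R$-linear map $\psi:H_k(X)\to R$. Its image is infinite dimensional, and so $\psi(\sigma\eta)\neq0$ for some $\eta\in H_{k-1}(\Omega X)$. Since the cycles are a direct summand of the chains, $\psi$ is induced by an $R$-linear cocycle. Extracting a suitable coefficient of the Laurent polynomials, we obtain a cocycle with values in $\K$ and finite support. Its class $\omega\in H^k(X)$ vanishes outside a compact set $D\subset X$ and satisfies $\omega(\sigma\eta)\neq0$.

Fix $\nu\geq2$ with $d:=\nu(k-1)>2n$, and fix $t>\kappa d$. For a large integer $q$ and $1\leq i\leq\nu$, let $\omega_i$, $\eta_i$, $D_i$, $x_i$ be the translates of $\omega$, $\eta$, $D$, $x$ by $z^{iq}$. Then $\omega_i(\sigma\eta_{i'})=0$ for $i\neq i'$. Let $\ev:\hat\Lambda\times S^1\to X$ be the evaluation, and consider the slant products
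\[
\bar\omega_i:=\ev^*\omega_i/[S^1]\in H^{k-1}(\hat\Lambda).
\]
The class $\bar\omega_i$ vanishes on the open set of loops that miss $D_i$. If $q$ is large, no loop of $\hat\Lambda^t$ meets both $D_1$ and $D_2$. Hence the cup product $\bar\omega_1\cdots\bar\omega_\nu$ vanishes on $\hat\Lambda^t$. By Lemma~\ref{l:bounds}(b), it vanishes on all of $H_d(\hat\Lambda)$.

On the other hand, join the points $x_1,\dots,x_\nu$ cyclically by fixed paths. Inserting a loop at each $x_i$ defines a map $\prod_i\Omega_{x_i}X\to\hat\Lambda$. The classes $\bar\omega_i$ are additive under concatenation: each one pulls back to the sum of its restrictions to the factors. Moreover $\bar\omega_i(\eta_{i'})=\pm\omega_i(\sigma\eta_{i'})$. It follows that $\bar\omega_1\cdots\bar\omega_\nu$ takes the value $\pm\omega(\sigma\eta)^\nu\neq0$ on the image of $\eta_1\times\dots\times\eta_\nu$. This is a contradiction.
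\end{proof}

\begin{lem}\label{l:one_generator}
The algebra $H^*(X;\Q)$ is generated by at most one element.
\end{lem}

\begin{proof}
The module $H_*(X;\Z)$ is finitely generated over $\Z[z^{\pm1}]$. By Lemma~\ref{l:finite_dimensional} it is annihilated by an integral polynomial with non-zero constant term. Let $p$ be a prime that divides neither the constant nor the leading coefficient. Then $H_*(X;\Z_{(p)})$ is finitely generated over $\Z_{(p)}$. Since $X$ is simply connected, the Serre spectral sequence gives the same for each $H_d(\hat\Lambda;\Z_{(p)})$. Hence
\begin{equation}\label{e:compare_fields}
\dim H_d(\hat\Lambda;\Q)\leq\dim H_d(\hat\Lambda;\F_p).
\end{equation}

We claim that $z$ acts with finite order on $H_*(\hat\Lambda;\F_p)$. This space is naturally isomorphic to the Hochschild homology of the differential graded algebra $C_*(\Omega X;\F_p)$ \cite{Goo85}. Thus $z$, which is homotopic to a based map, acts through an automorphism of this algebra in the homotopy category. The algebra has a minimal model $(TV,\diff)$, where $TV$ is the tensor algebra on the reduced homology of $X$ shifted down by one degree \cite{BL77}. Every automorphism in the homotopy category is represented by an endomorphism of the model. Now $V$ is a finite set concentrated in positive degrees, so that $TV$ is finite in each degree and has only finitely many graded endomorphisms. The claim follows.

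After replacing $M$ by a finite cover, we may assume that $z$ acts trivially. The Wang sequence then shows that $H_d(\hat\Lambda;\F_p)\to H_d(\Lambda;\F_p)$ is injective. By Lemma~\ref{l:bounds}(b) and~\eqref{e:compare_fields}, the rational Betti numbers of $\hat\Lambda$ are bounded. The theorem of Vigu\'e-Poirrier and Sullivan \cite{VS76} states that, for a simply connected space with finite dimensional rational cohomology, these numbers are unbounded whenever the cohomology algebra requires two generators. This proves the lemma.
\end{proof}

We restate the main theorem before completing its proof.
\vspace{5pt}

\noindent\textbf{Theorem~\ref{t:main}.} \textsl{A closed connected Finsler manifold of dimension at least two, whose fundamental group has an infinite cyclic subgroup of finite index, has infinitely many contractible closed geodesics.}

\begin{proof}
We keep the assumptions of this subsection. Since $H_n(X;\Q)=0$ and $H_n(M;\Q)\neq0$, the Wang sequence provides a non-zero class in $H_{n-1}(X;\Q)$ that is fixed by $z$. By Lemma~\ref{l:one_generator}, $H^*(X;\Q)=\Q[y]/(y^{h+1})$ with $h\geq1$. Some non-zero power $y^i$ with $i\geq1$ is fixed by $z$, and so $z^*y=\pm y$.

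We claim that $H:=H_*(X;\Z)$ is a finitely generated abelian group. It is finitely generated over the Noetherian ring $\Z[z^{\pm1}]$. Its quotient by the torsion subgroup embeds in $H\otimes\Q$, where $z^2$ acts as the identity, so this quotient is finitely generated over $\Z$. The torsion subgroup is a finitely generated $\Z[z^{\pm1}]$-module, and hence it has finite exponent. For each prime $p$, its subgroup of elements killed by $p$ is a quotient of $H_{*+1}(X;\F_p)$, which is finite by Lemma~\ref{l:finite_dimensional}. The torsion subgroup is therefore finite, and the claim follows. Being simply connected, $X$ is homotopy equivalent to a finite complex.

The minimal model of $X$ has the single generator $y$ if $y$ has odd degree. Otherwise it has generators $y,y'$ with $\diff y'=y^{h+1}$. In both cases an automorphism that fixes $y$ is the identity. Hence all powers of $z^2$ become homotopic to the identity after rationalization. For a simply connected finite complex, rationalization is finite-to-one on homotopy classes of self-maps \cite[Section~II.5]{HMR75}. Therefore some power $z^m$, with $m\geq1$, is homotopic to the identity of $X$.

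The finite cover $X/\langle z^m\rangle$ of $M$ is homotopy equivalent to the mapping torus of $z^m$, and thus to $S^1\times X$. The reduced rational homology of $X$ is non-zero. Theorem~\ref{t:product} now contradicts~\eqref{e:finite}.
\end{proof}

\begin{rem}\label{r:higher_rank}
Our argument does not cover all non-aspherical manifolds with infinite abelian fundamental group. Consider a principal $S^3$-bundle over $T^4$ with non-zero Euler class. Its total space is rationally non-trivial as a bundle over every finite cover of the base, and no finite cover of it splits off a circle up to homotopy. The homotopy $I_s$ of Section~\ref{s:Bangert} is then not available. It is this homotopy that bounds $v(t)$ in Lemma~\ref{l:few_bad} and controls $\coker u^j$ in Lemma~\ref{l:little_homology}, and we do not know a substitute for it.\hfill\qed
\end{rem}

\begin{thebibliography}{HMR75}

\bibitem[Ban80]{Ban80} V.~Bangert, \emph{Closed geodesics on complete surfaces}, Math. Ann. \textbf{251} (1980), 83--96.

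\bibitem[Ban93]{Ban93} V.~Bangert, \emph{On the existence of closed geodesics on two-spheres}, Internat. J. Math. \textbf{4} (1993), 1--10.

\bibitem[BH84]{BH84} V.~Bangert and N.~Hingston, \emph{Closed geodesics on manifolds with infinite abelian fundamental group}, J. Differential Geom. \textbf{19} (1984), 277--282.

\bibitem[BL77]{BL77} H.~J. Baues and J.-M. Lemaire, \emph{Minimal models in homotopy theory}, Math. Ann. \textbf{225} (1977), 219--242.

\bibitem[Bot56]{Bot56} R.~Bott, \emph{On the iteration of closed geodesics and the Sturm intersection theory}, Comm. Pure Appl. Math. \textbf{9} (1956), 171--206.

\bibitem[CDZ26]{CDZ26} Z.~Chen, S.~Deng, and H.~Zhang, \emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces}, arXiv:2610.21054.

\bibitem[\c{C}GG24]{CGG24} E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards HZ- and multiplicity conjectures}, preprint, 2024.

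\bibitem[CM24]{CM24} G.~Contreras and M.~Mazzucchelli, \emph{Closed geodesics and the first Betti number}, arXiv:2407.02995.

\bibitem[Fra92]{Fra92} J.~Franks, \emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. \textbf{108} (1992), 403--418.

\bibitem[GM69]{GM69} D.~Gromoll and W.~Meyer, \emph{Periodic geodesics on compact Riemannian manifolds}, J. Differential Geom. \textbf{3} (1969), 493--510.

\bibitem[Goo85]{Goo85} T.~G. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985), 187--215.

\bibitem[Gut09]{Gut09} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009), 1917--1987.

\bibitem[HMR75]{HMR75} P.~Hilton, G.~Mislin, and J.~Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland Mathematics Studies, vol.~15, North-Holland, 1975.

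\bibitem[Lu15]{Lu15} G.~Lu, \emph{Methods of infinite dimensional Morse theory for geodesics on Finsler manifolds}, Nonlinear Anal. \textbf{113} (2015), 230--282.

\bibitem[Mat80]{Mat80} H.-H. Matthias, \emph{Zwei Verallgemeinerungen eines Satzes von Gromoll und Meyer}, Bonner Math. Schriften, vol.~126, 1980.

\bibitem[Maz15]{Maz15} M.~Mazzucchelli, \emph{Isometry-invariant geodesics and the fundamental group}, Math. Ann. \textbf{362} (2015), 265--280.

\bibitem[Mer77]{Mer77} F.~Mercuri, \emph{The critical points theory for the closed geodesics problem}, Math. Z. \textbf{156} (1977), 231--245.

\bibitem[MM17]{MM17} L.~Macarini and M.~Mazzucchelli, \emph{Isometry-invariant geodesics and the fundamental group, II}, Adv. Math. \textbf{308} (2017), 671--698.

\bibitem[Nab96]{Nab96} A.~Nabutovsky, \emph{Fundamental group and contractible closed geodesics}, Comm. Pure Appl. Math. \textbf{49} (1996), 1257--1270.

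\bibitem[Ope26]{Ope26} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Rad92]{Rad92} H.-B. Rademacher, \emph{Morse-Theorie und geschlossene Geod\"atische}, Bonner Math. Schriften, vol.~229, 1992.

\bibitem[Sei15]{Sei15} P.~Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. \textbf{25} (2015), 942--1007.

\bibitem[She22]{She22} E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. (2) \textbf{195} (2022), 775--839.

\bibitem[Sul75]{Sul75} D.~Sullivan, \emph{Differential forms and the topology of manifolds}, Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975, pp.~37--49.

\bibitem[SZ21]{SZ21} E.~Shelukhin and J.~Zhao, \emph{The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. \textbf{19} (2021), 1101--1188.

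\bibitem[SZ23]{SZ23} E.~Shelukhin and J.~Zhang, \emph{Remark on non-contractible closed geodesics and homotopy groups}, arXiv:2307.13877.

\bibitem[VS76]{VS76} M.~Vigu\'e-Poirrier and D.~Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. \textbf{11} (1976), 633--644.

\bibitem[Zil83]{Zil83} W.~Ziller, \emph{Geometry of the Katok examples}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 135--157.

\end{thebibliography}

\end{document}
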